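\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}_{2}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}

\begin{document}

\begin{center}
\bf\large SMOOTH HYPERPLANE SECTIONS WHOSE COMPLEMENT IS A COTANGENT BUNDLE
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We classify the complex projective manifolds in which the complement of a
smooth hyperplane section is symplectically the cotangent bundle of a closed
manifold. They are exactly the equivariant completions of the symmetric spaces
of rank one. No group action is assumed. We also determine the affine
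homogeneous spaces of reductive groups which can be completed, equivariantly or
not, by a smooth ample divisor.
\end{abstract}

{\small\textit{keywords}: Cotangent bundles, Fano varieties, symmetric spaces,
secant varieties.}

{\small Mathematics Subject Classification 2020: 14J45, 14M17, 14N07, 32J05,
53D40}

\bigskip

Let $X$ be a complex projective manifold and let $D\subset X$ be a smooth ample
divisor. The complement $U=X\setminus D$ is a Stein manifold, so it has a
symplectic completion $\widehat U$. Biran \cite{Bi} showed that $X$ is the
union of a symplectic disc bundle over $D$ and of an isotropic skeleton, onto
which $U$ retracts. The skeleton is usually very singular. The simplest
situation occurs when it is a closed Lagrangian submanifold $L$ and
$\widehat U$ is the cotangent bundle $T^{*}L$. Audin \cite{Au} studied this
situation in connection with periodic geodesic flows.

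The known examples come from the compact symmetric spaces of rank one. We call
them the \emph{standard pairs}.
\[
\begin{array}{c|c|c|c|c}
 & X & D & U & L\\ \hline
1 & Q^{n} & Q^{n-1} & SO_{n+1}/SO_{n} & S^{n}\\
2 & \PP^{n} & Q^{n-1} & SO_{n+1}/O_{n} & \RR P^{n}\\
3 & \PP^{m}\times\PP^{m} & \PP(T_{\PP^{m}}) & SL_{m+1}/GL_{m} & \CC P^{m}\\
4 & \GG_{2}(2m+2) & \mathbb{IG}_{2}(2m+2) &
    Sp_{2m+2}/(Sp_{2}\times Sp_{2m}) & \mathbb{H}P^{m}\\
5 & E_{6}/P_{1} & F_{4}/P_{4} & F_{4}/Spin_{9} & \mathbb{O}P^{2}
\end{array}
\]
Here $Q^{n}$ is the smooth quadric, $\GG_{2}(k)$ is the Grassmannian of
$2$-planes in $\CC^{k}$, and $\mathbb{IG}_{2}(k)$ is the symplectic
Grassmannian. We are interested in the problem of deciding whether there are
other examples.

The earlier results either assume more structure or reach only topological
conclusions. Ahiezer \cite{Ah} obtained the standard pairs assuming that a
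semisimple group acts on $X$ with orbits $U$ and $D$. Burns and Leung
\cite{BL} proved that $X$ is a quadric when $U$ is the entire Grauert tube of a
Zoll sphere. McLean \cite{Mc} bounded the growth of the loop space homology of
$L$ whenever $T^{*}L$ is an affine variety. Frauenfelder, Labrousse and
Schlenk \cite{FLS} extended the Bott--Samelson theorem to periodic Reeb flows,
which restricts the cohomology of $L$. The analogous problem for $U=\CC^{n}$,
raised by van de Ven, was solved by Li and Zhou \cite{LZ}; see also Peternell
\cite{Pe}.

We solve the problem for hyperplane sections, in every dimension.

\begin{mainthm}\label{main}
Let $X\subset\PP^{N}$ be a projective manifold of dimension $n\geq2$ and let
$D$ be a smooth hyperplane section. The following conditions are equivalent:
\begin{enumerate}
\item $\widehat U$ is symplectomorphic to the cotangent bundle of a closed
manifold;
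\item $U$ is biholomorphic to an affine homogeneous space of a connected
reductive group;
\item $(X,D)$ is isomorphic to a standard pair.
\end{enumerate}
\end{mainthm}

Much of the proof needs only the ampleness of $D$. In that generality we
obtain the following two statements.

\begin{mainthm}\label{ample}
Let $D$ be a smooth ample divisor in a projective manifold $X$ of dimension
$n\geq2$. Suppose that $\widehat U$ is symplectomorphic to $T^{*}L$, with $L$
closed. Then one of the following holds:
\begin{enumerate}
\item $(X,D)$ is a standard pair of one of the first three families;
\item $n=md$ with $m\geq2$ and $d\in\{4,8\}$, and
\[
Pic(X)=\ZZ D,\qquad -K_{X}=\tfrac{n+d}{2}\,D .
\]
The primitive cohomology of $X$ has dimension one in the degrees
$0,d,\dots,md$ and vanishes in the other degrees. The manifold $L$ is simply
connected, $H^{*}(L,\QQ)=\QQ[u]/(u^{m+1})$ with $\deg u=d$, and
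$H_{j}(L,\FF)=0$ for $0<j<d$.
\end{enumerate}
Moreover, $(X,D)$ is always standard if $n\leq 11$.
\end{mainthm}

\begin{mainthm}\label{homog}
Let $G/H$ be an affine homogeneous space of a connected reductive group, of
dimension at least two. Then $G/H$ is biholomorphic to the complement of a
smooth ample divisor in a projective manifold if and only if it is
biholomorphic to one of the spaces $U$ in the table.
\end{mainthm}

Thus very ampleness can be dropped from Theorem \ref{main} unless $n$ is a
multiple of $4$ and $n\geq12$. In those dimensions we do not know whether an
ample divisor as in the second case of Theorem \ref{ample} must be very ample.

Two ideas in the proof are taken from the work on $\CC^{n}$. One is to read the
Fano index from the Reeb orbits around $D$, as in \cite{LZ}. The other is to
apply the Libgober--Wood formula to both $X$ and $D$, as in \cite{Pe}. For
$\CC^{n}$, and for the first three families, these numerical data determine $X$
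by classical theorems. No such theorem is available for the last two families.
We identify them as the extremal cases of Barth's theorem among the
conic-connected manifolds (Theorem \ref{extremal}).

The first section fixes the notation and collects the results that we quote.
In the second one we compute the cohomology and the index of $X$ when $U$ is
simply connected. The third one contains the proofs of Theorems \ref{ample} and
\ref{homog}. In the fourth one we study the secant variety of $X$ and prove
Theorem \ref{main}.

\section{Notation and known results}

\subsection{The symplectic completion}\label{completion}

Throughout, $X$ is a connected projective manifold of dimension $n\geq2$ and
$D$ is a smooth ample divisor, defined by a section $s$. For a metric of
positive curvature on $\mathcal{O}_{X}(D)$, the function $-\log\|s\|^{2}$ on
$U$ is exhausting and strictly plurisubharmonic, and its critical set is
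compact. A large sublevel set $W$ is a Liouville domain, and $\widehat U$ is
its completion. Any other function with these three properties gives a
symplectomorphic completion (see \cite{EG} and \cite{CE}, Chapter 11). In
particular, $\widehat U$ depends only on the complex manifold $U$.

The boundary $Y=\partial W$ is a principal circle bundle over $D$; we call its
fibre the \emph{meridian}. The pair $(W,Y)$ is $(n-1)$-connected. Hence
$\pi_{1}(Y)\to\pi_{1}(U)$ is onto, and $H_{j}(Y)\cong H_{j}(U)$ for
$j\leq n-2$.

Suppose that $U=G/H$ is affine, with $G$ connected and reductive. Embed $U$ as
a closed orbit in a representation, with a Hermitian norm invariant under a
maximal compact subgroup $K$. By the Kempf--Ness theorem, the critical set of
$\|v\|^{2}$ on $U$ is a single orbit $L=K/K_{0}$. It is a nondegenerate
minimum, and $G/H$ is its complexification. Therefore
$\widehat U\cong T^{*}L$.

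In each row of the table, the smooth members of $|D|$ form one orbit of
$Aut(X)$. They correspond, respectively, to the non-isotropic vectors, to the
nondegenerate symmetric, bilinear and skew forms, and to the invertible
elements of the exceptional Jordan algebra. So a standard pair is determined by
$X$ and the class of $D$.

\subsection{Loop spaces}

We denote by $\Lambda L$ and $\Omega L$ the free and the based loop space of
$L$. We write $\beta_{j}$ for the Betti numbers with coefficients in $\FF$.

\begin{prop}\label{floer}
Suppose that $\widehat U$ is symplectomorphic to $T^{*}L$, with $L$ closed.
\begin{enumerate}
\item Every loop in $U$ is freely homotopic to a power of the meridian.
\item If $U$ is simply connected, then $c_{1}(X)=\iota[D]$ for an integer
$\iota$. Moreover there is a spectral sequence, with differentials of degree
$-1$, which converges to $H_{*}(\Lambda L,\FF)$ and whose first page has in
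total degree $j$ the dimension
\begin{equation}\label{page}
r_{j}=\beta_{j}(L)+\sum_{k\geq1}\beta_{j-\mu_{k}}(Y),\qquad
\mu_{k}=2k(\iota-1)-(n-1).
\end{equation}
\end{enumerate}
\end{prop}

{\em Proof.} We combine two known descriptions of the symplectic cohomology
$SH^{*}(\widehat U,\FF)$. A symplectomorphism of completed Liouville domains is
isotopic to an exact one (\cite{CE}, Lemma 11.2), so it preserves this
invariant.

By Viterbo's theorem, $SH^{*}(T^{*}L,\FF)\cong H_{*}(\Lambda L,\FF)$,
compatibly with free homotopy classes. For simply connected $L$, the degree
$n-j$ on the left corresponds to the degree $j$ on the right (see \cite{Ab}).

On the other hand, $SH^{*}(\widehat U,\FF)$ is computed by a complex whose
generators are constant loops and iterates of the meridian. Every component of
$\Lambda L$ has nonzero homology, so the first statement follows.

If $U$ is simply connected, then $H^{2}(U,\ZZ)$ has no torsion. Since
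$2c_{1}(T^{*}L)=0$, we get $c_{1}(U)=0$, that is $c_{1}(X)\in\ZZ[D]$. The
action filtration gives a spectral sequence converging to
$SH^{*}(\widehat U,\FF)$ with first page
\[
H^{*}(U)\oplus\bigoplus_{k\geq1}H^{*}(Y)\,t^{k},\qquad \deg t=2(1-\iota)
\]
(see \cite{Se}, \S3, and \cite{GP}). Poincar\'e duality on $L$ and on $Y$ turns
this into (\ref{page}). $\square$

\begin{thm}[see \cite{VS}]\label{vs}
Let $L$ be a closed simply connected manifold of positive dimension. Infinitely
many rational Betti numbers of $\Lambda L$ are nonzero. They are bounded if and
only if the ring $H^{*}(L,\QQ)$ is generated by one element.
\end{thm}

\subsection{Entry loci}

Let $V\subset\PP^{N}$ be a nonlinear projective manifold of dimension $n$ which
spans $\PP^{N}$. We denote by $SV$ its secant variety and by
$\delta=2n+1-\dim SV$ its secant defect. The manifold $V$ is
\emph{conic-connected} if two general points lie on a smooth conic of $V$. It
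is \emph{LQEL of type $\delta$} if two general points lie on a quadric of
dimension $\delta$ contained in $V$; this quadric is then smooth. It is
\emph{QEL} if moreover, for general $p\in SV$, the secant lines through $p$ cut
a single such quadric on $V$. For a general $x\in V$, we denote by
$Z_{x}\subset\PP(T_{x}V)$ the variety of the lines of $V$ through $x$.

\begin{thm}[see \cite{Ru}, \cite{IR1} and \cite{IR2}]\label{lqel}
\
\begin{enumerate}
\item If $C\subset V$ is a conic through two general points, then
$-K_{V}\cdot C\leq n+\delta$. Equality holds if and only if $V$ is LQEL.
\item If $V$ is LQEL of type $\delta\geq3$, then $V$ is a Fano manifold and
$Pic(V)$ is generated by $\mathcal{O}_{V}(1)$. Moreover $Z_{x}$ is a QEL
manifold of type $\delta-2$ and dimension $\frac{n+\delta}{2}-2$, with
$SZ_{x}=\PP^{n-1}$.
\item If $V$ is QEL and $SV=\PP^{N}$, then $V$ is linearly normal.
\item Suppose that $V$ is conic-connected and linearly normal, with Picard
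number at least two. Then $V$ is a Segre variety $\PP^{a}\times\PP^{b}$, or a
hyperplane section of a Segre variety with $a,b\geq2$, or the image of
$\PP^{n}$ by the quadrics through a linear subspace $\PP^{s}$, with
$0\leq s\leq n-2$.
\end{enumerate}
\end{thm}

\begin{thm}[see \cite{Mo} and \cite{HH}]\label{mok}
Let $V\subset\PP^{N}$ be a Fano manifold with Picard number one, covered by
lines. Suppose that $Z_{x}\subset\PP(T_{x}V)$ is projectively equivalent, for
general $x$, to the variety of lines through a point of an irreducible compact
Hermitian symmetric space $S$. Then $V\cong S$.
\end{thm}

We denote by $\mathbb{S}$ the ten-dimensional spinor variety. The varieties of
lines through a point of $Q^{n}$, $\GG_{2}(k)$, $\mathbb{S}$ and $E_{6}/P_{1}$
are, respectively, $Q^{n-2}$, $\PP^{1}\times\PP^{k-3}$, $\GG_{2}(5)$ and
$\mathbb{S}$, in their minimal embeddings.

\section{Simply connected complements}\label{simply}

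\subsection{A relation between Chern numbers}

The first lemma involves neither symplectic geometry nor the fundamental group.

\begin{lem}\label{chern}
Suppose that $H^{*}(U,\QQ)=\QQ[u]/(u^{m+1})$ with $\deg u=d$ and $n=md$.
Suppose also that $c_{1}(X)=\iota[D]$ in $H^{2}(X,\QQ)$, for some
$\iota\in\QQ$.
\begin{enumerate}
\item If $d$ is even, the primitive cohomology of $X$ has dimension one in the
degrees $0,d,\dots,md$ and vanishes in the other degrees. Moreover $2\iota-n$
is $d$ or $2$.
\item If $d$ is odd, then $m=1$ and $2\iota-n$ is $d$ or $1$.
\end{enumerate}
\end{lem}

{\em Proof.} Let $P^{k}$ be the primitive part of $H^{k}(X,\QQ)$ and let $E$ be
the vanishing part of $H^{n-1}(D,\QQ)$. The Gysin sequence and the Lefschetz
theorems give $H^{k}(U,\QQ)\cong P^{k}$ for $k<n$, and an exact sequence
\[
0\to P^{n}\to H^{n}(U,\QQ)\to E\to0 .
\]
If $m\geq2$, then $d$ is even and $u$ extends to $X$. Hence $u^{m}$ extends too
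and $E=0$. If $m=1$, recall that a Hodge structure of odd weight has even
dimension. So $E=0$ for $n$ even, while $P^{n}=0$ and $\dim E=1$ for $n$ odd.
In all cases, $X$ and $D$ have only classes of type $(p,p)$.

For a projective manifold $M$ of dimension $r$ with this property, the formula
of Libgober and Wood \cite{LW} reads
\[
c_{1}c_{r-1}[M]=\sum_{p}b_{2p}(M)\Big(6\big(p-\tfrac r2\big)^{2}-\tfrac r2\Big).
\]
A primitive class of degree $k$ generates a Lefschetz string of length
$\ell=r-k+1$, which contributes $\ell(\ell^{2}-1-r)/2$ to this sum. Put
$A_{X}=c_{1}c_{n-1}[X]$ and $A_{D}=c_{1}c_{n-2}[D]$. By the normal sequence,
$c_{1}(D)=(\iota-1)D|_{D}$ and
$c_{n-1}(X)\cdot D=\chi(D)+c_{n-2}(D)\cdot D|_{D}$. Therefore
\begin{equation}\label{lw}
(\iota-1)A_{X}=\iota(\iota-1)\chi(D)+\iota A_{D}.
\end{equation}

Let $d$ be even, and let $t$ run over $0,d,\dots,md$. The strings of $X$ have
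lengths $t+1$ and those of $D$ have lengths $t$. Thus
\[
2A_{X}=\sum(t+1)(t^{2}+2t-n),\qquad 2A_{D}=\sum t(t^{2}-n),\qquad
\chi(D)=\sum t .
\]
With $a=\iota-1$, the relation (\ref{lw}) becomes
\[
\sum\big(t^{3}-3at^{2}+(2a^{2}-n)t+an\big)=0 .
\]
The averages of $t$, $t^{2}$ and $t^{3}$ are $n/2$, $n(2n+d)/6$ and
$n^{2}(n+d)/4$. Substituting them and dividing by $n$, we find
\[
\Big(a-\frac n2\Big)\Big(a-\frac{n+d}{2}+1\Big)=0 .
\]

Let $d=n$ be odd. Then $X$ has one string, of length $n+1$, and $D$ has two
strings, of lengths $n$ and $1$. So $2A_{X}=n(n+1)^{2}$,
$2A_{D}=(n-1)^{2}(n+1)$ and $\chi(D)=n+1$. The relation (\ref{lw}) becomes
$(\iota-n)(2\iota-n-1)=0$. $\square$

\subsection{The index}

{\em For the rest of this section, $\widehat U$ is symplectomorphic to $T^{*}L$
and $L$ is closed and simply connected.} The constant loops are a retract of
$\Lambda L$, so
\begin{equation}\label{retract}
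H_{*}(\Lambda L)=H_{*}(L)\oplus H_{*}(\Lambda L,L).
\end{equation}

\begin{prop}\label{index}
We have $H^{*}(L,\QQ)=\QQ[u]/(u^{m+1})$ with $\deg u=d\geq2$ and $n=md$.
Moreover $\iota=(n+d)/2$.
\end{prop}

{\em Proof.} The rational Betti numbers of $\Lambda L$ are at most
$\beta_{j}(\Lambda L)$, hence at most $r_{j}$. If $\iota\leq1$, then $r_{j}=0$
for large $j$, against Theorem \ref{vs}. So $\iota\geq2$ and the numbers
$r_{j}$ are bounded. Theorem \ref{vs} gives the first statement.

Put $e=2\iota-n$, so that $\mu_{1}=e-1$ and $\mu_{2}=n+2e-3$. By Lemma
\ref{chern}, we have to exclude two cases.

Suppose that $e=1$, with $n\geq3$ odd. Then $\mu_{1}=0$, $\mu_{2}\geq2$ and
$\beta_{1}(Y)=0$. Hence $r_{-1}=r_{1}=0$ and $r_{0}=2$. This is impossible,
because $\Lambda L$ is connected.

Suppose that $e=2$ and $d\geq4$. Then $\mu_{1}=1$, $\mu_{2}\geq5$ and
$\beta_{1}(Y)=0$. Hence $r_{0}=r_{1}=1$ and $r_{2}=\beta_{2}(L)$. The group
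\[
\Gamma=H_{1}(\Lambda L,L;\ZZ)\cong\pi_{2}(L)\cong H_{2}(L,\ZZ)
\]
is finite. If its order is even, then $H_{2}(\Lambda L,L;\FF)\neq0$ by
universal coefficients. By (\ref{retract}) we get
$\beta_{2}(\Lambda L)>r_{2}$, which is absurd. If its order is odd, then
$r_{2}=0$ and $\beta_{1}(\Lambda L)=0$. The generator of degree one must then
cancel the generator of degree zero. This gives $\beta_{0}(\Lambda L)=0$, which
is again absurd. $\square$

\subsection{The degree of the generator}

We need a small part of the Bott--Samelson theorem. We derive it from
(\ref{page}), because we do not assume that $Y$ is contactomorphic to a unit
cotangent bundle, as one would need in order to apply \cite{FLS}.

\begin{prop}\label{adams}
If $m\geq2$ and $d\geq4$, then $H_{j}(L,\FF)=0$ for $0<j<d$, and $d$ is $4$ or
$8$.
\end{prop}

{\em Proof.} All the coefficients are in $\FF$. We have $\mu_{1}=d-1$ and
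$\mu_{2}>2d-2$. By (\ref{page}) and (\ref{retract}),
\begin{equation}\label{bound}
\dim H_{j}(\Lambda L,L)\leq\beta_{j-d+1}(Y)\qquad\text{for }j\leq2d-2 .
\end{equation}
We use the Serre spectral sequence
\[
H_{a}(L)\otimes\widetilde H_{b}(\Omega L)\Rightarrow H_{a+b}(\Lambda L,L).
\]

Let $\nu$ be the least positive integer with $H_{\nu}(L)\neq0$, so that
$2\leq\nu\leq d$. Then
$H_{\nu-1}(\Lambda L,L)\cong H_{\nu-1}(\Omega L)\cong H_{\nu}(L)$. By
(\ref{bound}), $\nu=d$ and $\beta_{d}(L)=1$. Since $d-1\leq n-2$, we also have
$H_{j}(Y)=0$ for $0<j<d$. Using (\ref{bound}) again, we obtain
$H_{j}(\Lambda L,L)=0$ for $d\leq j\leq2d-2$.

In total degree at most $2d-2$, the spectral sequence has only terms with
$a=0$. The only differential which can reach them is
\[
H_{d}(L)\otimes H_{d-1}(\Omega L)\to H_{2d-2}(\Omega L).
\]
By the Hurewicz theorem modulo odd torsion, some map $S^{d}\to L$ is an
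isomorphism on $H_{d}$. For the even sphere $S^{d}$, the corresponding integral
differential is multiplication by $\pm2$ (see \cite{CJY}). So our differential
vanishes by naturality. We conclude that $H_{j}(\Omega L)=0$ for
$d\leq j\leq2d-2$.

Thus, up to degree $2d-2$, the cohomology of $\Omega L$ is spanned by $1$ and
by a class $y$ of degree $d-1$. In the path fibration, $y$ transgresses to the
generator $v$ of $H^{d}(L)$. No differential can reach $H^{j}(L)$ for
$d<j<2d$, so these groups vanish. No differential can reach $v\otimes y$, so its
image $v^{2}$ is nonzero. By Adams' theorem on the Hopf invariant \cite{Ad},
$d$ is $4$ or $8$. $\square$

\section{Ample divisors}

{\em Proof of Theorem \ref{ample}.} The meridian is central in $\pi_{1}(Y)$,
hence in $\pi_{1}(U)$. By Proposition \ref{floer}, it generates $\pi_{1}(U)$.
So $X$ is simply connected, and $\pi_{1}(U)$ is the cokernel of the map
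$H_{2}(X,\ZZ)\to\ZZ$ given by the intersection with $D$. Therefore
$\pi_{1}(U)=\ZZ/k$, where $D\sim kA$ and $A$ is primitive in $Pic(X)$.

Let $\pi:X'\to X$ be the cyclic cover of degree $k$ branched along $D$. The
reduced preimage $D'\in|\pi^{*}A|$ of $D$ is smooth and ample. Its complement
$U'$ is the universal cover of $U$. By \S\ref{completion}, the completion of
$U'$ is the cotangent bundle of the universal cover of $L$. Let $m$, $d$ and
$\iota'=(n+d)/2$ be the integers given by Proposition \ref{index} for
$(X',D')$. The Hurwitz formula gives
\begin{equation}\label{hurwitz}
-K_{X}\sim(\iota'+k-1)A .
\end{equation}

Suppose that $m=1$. Then $-K_{X}\sim(n+k-1)A$. By the Kobayashi--Ochiai theorem
\cite{KO}, either $k=1$ and $X=Q^{n}$, or $k=2$ and $X=\PP^{n}$. In both cases
$A$ is the hyperplane class. We obtain the first two families.

Suppose that $m\geq2$, so that $d$ is even and $d\leq n-2$. By the Lefschetz
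theorem, $H^{d}(X,\QQ)\cong H^{d}(D,\QQ)\cong H^{d}(X',\QQ)$. Hence the
covering group fixes the generator of $H^{*}(U',\QQ)$, and $U$ has the same
rational cohomology ring as $U'$. We apply Lemma \ref{chern} to $(X,D)$. By
(\ref{hurwitz}) we have $\iota-1=(\iota'-1)/k$, so the lemma gives
\[
\frac{n+d-2}{2k}\geq\frac n2 .
\]
This forces $k=1$. So the results of \S\ref{simply} apply to $(X,D)$ itself.

If $d=2$, then $b_{2}(X)=2$ and $-K_{X}\sim(m+1)D$, with $n=2m$. By a theorem
of Wi\'sniewski \cite{Wi}, $X=\PP^{m}\times\PP^{m}$. Then $D$ has bidegree
$(1,1)$, and we obtain the third family. If $d\geq4$, then $b_{2}(X)=1$. We are
in the second case of the theorem, by Lemma \ref{chern} and Propositions
\ref{index} and \ref{adams}.

Finally, suppose that the second case occurs with $n\leq11$. Then $n=8$, the
index is $6$ and $b_{4}(X)=2$. By the classification of the Fano manifolds of
index $n-2$ (see \cite{Mu} and \cite{Me}), $X$ is a weighted complete
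intersection, a linear section of $\mathbb{S}$, or $\GG_{2}(6)$. Only the last
one has $b_{4}=2$. $\square$

\medskip

{\em Proof of Theorem \ref{homog}.} The standard pairs give one implication.
For the other one, recall that the completion of $G/H$ is $T^{*}L$, with
$L=K/K_{0}$. We can replace $K$ by its effective quotient. In the first case of
Theorem \ref{ample} there is nothing to prove.

In the second case, we use the classification of the simply connected compact
homogeneous spaces whose rational cohomology is generated by one element (see
\cite{KZ}). If the generator has degree $4$ or $8$ and nonzero square, then
$K/K_{0}$ is one of the symmetric spaces $\mathbb{H}P^{m}$, $\mathbb{O}P^{2}$
and $G_{2}/SO(4)$. The last one is excluded, because its second homology group
is $\ZZ/2$. The complexifications of the other two are the last two spaces of
the table. $\square$

\section{Hyperplane sections}

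In this section $h$ denotes the hyperplane class. Let $d\geq2$ be even. We say
that a projective manifold $V\subset\PP^{N}$ \emph{satisfies $(P_{d})$} if it
has a nonzero real primitive cohomology class of type $(d/2,d/2)$. This implies
that $d\leq\dim V$ and that $V$ is not linear. We always suppose that $V$ spans
$\PP^{N}$.

\subsection{Primitive classes and secant lines}

The inequality in the next lemma is a case of Barth's theorem \cite{Ba}. We
prove it by a computation which also describes the case of equality.

\begin{lem}\label{secant}
If $V$ satisfies $(P_{d})$, then $\delta\leq d$. Suppose moreover that $V$ is
LQEL of type $d$. Then a general point of $V$ lies on a smooth quadric
$Q\subset V$ of dimension $d$ whose two families of linear subspaces of
dimension $d/2$ have different classes in $H_{d}(V,\QQ)$.
\end{lem}

{\em Proof.} Let $n=\dim V$ and let $u$ be a class given by $(P_{d})$. The
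blow-up of $V\times V$ along the diagonal maps to the Grassmannian of lines of
$\PP^{N}$. Let $\Sigma$ be the pull-back of the universal line. It is a
projective manifold of dimension $2n+1$, with morphisms
\[
\rho:\Sigma\to V\times V,\qquad f:\Sigma\to\PP^{N},\qquad f(\Sigma)=SV .
\]
Put $\zeta=f^{*}h$ and $M=2n+1-d$. We mark with the indices $1$ and $2$ the
classes coming from the two factors of $V\times V$.

Outside the diagonal, $\Sigma$ is the bundle of lines in
$\mathcal{O}(-h_{1})\oplus\mathcal{O}(-h_{2})$. Hence
\[
\rho_{*}\zeta^{M}=\sum_{i+j=M-1}h_{1}^{i}h_{2}^{j}+\gamma ,
\]
where $\gamma$ is the class of a cycle supported on the diagonal. The class
$u_{1}-u_{2}$ restricts to zero on the diagonal. Therefore
\begin{equation}\label{key}
\int_{\Sigma}\zeta^{M}(u_{1}-u_{2})^{2}
=2\deg V\int_{V}u^{2}h^{n-d}-2\Big(\int_{V}u\,h^{n-d/2}\Big)^{2}.
\end{equation}
The last integral vanishes, because $u\,h^{n-d+1}=0$. The first integral on the
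right is nonzero, by the Hodge--Riemann relations. Thus $\zeta^{M}\neq0$. This
means that $\dim SV\geq M$, that is $\delta\leq d$.

Now let $V$ be LQEL of type $d$. Then $\dim SV=M$, and $\zeta^{M}$ is a
multiple of the class of a general fibre of $f$. By (\ref{key}), such a fibre
has an irreducible component $F$ on which $u_{1}\neq u_{2}$. A general point
$(x,y,p)$ of $F$ is a general point of $\Sigma$.

Let $Q\subset V$ be a smooth quadric of dimension $d$ through $x$ and $y$. The
point $p$ lies in the span of $Q$, but not on $Q$. The projection from $p$
defines a linear involution $\sigma$ of $Q$. The triples $(z,\sigma z,p)$, with
$z\in Q$, form an irreducible subvariety of dimension $d$ of the fibre. It
passes through $(x,y,p)$, so it coincides with $F$. We conclude that
$\sigma^{*}(u|_{Q})\neq u|_{Q}$.

In particular $u|_{Q}$ is not a multiple of $h^{d/2}$. The classes of the two
families of linear subspaces form a basis of $H_{d}(Q,\QQ)$, and $h^{d/2}$
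takes the value one on both. So $u$ takes different values on them. $\square$

\begin{lem}\label{descend}
Let $d\geq4$. If $V$ is LQEL of type $d$ and satisfies $(P_{d})$, then $Z_{x}$
satisfies $(P_{d-2})$.
\end{lem}

{\em Proof.} Take $Q$ through $x$ as in Lemma \ref{secant}. Let
$\Pi^{+},\Pi^{-}\subset Q$ be linear subspaces of dimension $d/2$ through $x$,
one from each family. The lines of $Q$ through $x$ form a smooth quadric
$Q_{x}\subset Z_{x}$ of dimension $d-2$. The lines through $x$ in $\Pi^{\pm}$
form linear subspaces $\Pi_{x}^{\pm}\subset Q_{x}$.

The universal line over $Z_{x}$ defines a linear map
$H_{d-2}(Z_{x},\QQ)\to H_{d}(V,\QQ)$ which sends $[\Pi_{x}^{\pm}]$ to
$[\Pi^{\pm}]$. Hence the algebraic class
$\alpha=[\Pi_{x}^{+}]-[\Pi_{x}^{-}]$ of $Z_{x}$ is nonzero. We have
$h\cdot\alpha=0$, because this already holds in $Q_{x}$. Put $q=\dim Z_{x}$. By
the hard Lefschetz theorem, the Poincar\'e dual of $\alpha$ is $h^{q-d+2}w$ for
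a nonzero real class $w$ of type $(d/2-1,d/2-1)$. Since $h^{q-d+3}w=0$, the
class $w$ is primitive. $\square$

\subsection{The extremal cases}

\begin{lem}\label{segre}
Let $Z$ be a QEL manifold of type $2$ and dimension $q$, whose secant variety
is the ambient space. If $Z$ satisfies $(P_{2})$, then $Z$ is the Segre variety
$\PP^{1}\times\PP^{q-1}\subset\PP^{2q-1}$.
\end{lem}

{\em Proof.} The manifold $Z$ is conic-connected, and its Picard number is at
least two. It is linearly normal by Theorem \ref{lqel}(3), so
$h^{0}(\mathcal{O}_{Z}(1))=2q$. We go through the list of Theorem
\ref{lqel}(4).

For the image of $\PP^{q}$ by the quadrics through $\PP^{s}$, we have
\[
h^{0}(\mathcal{O}_{Z}(1))=\binom{q+2}{2}-\binom{s+2}{2}\geq2q+1 .
\]
For a hyperplane section of $\PP^{a}\times\PP^{b}$, we have
$h^{0}(\mathcal{O}_{Z}(1))=2q+(a-1)(b-1)+1$. So both cases are excluded. For
$\PP^{a}\times\PP^{b}$ we have $h^{0}(\mathcal{O}_{Z}(1))=2q+(a-1)(b-1)$, so
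$a=1$ or $b=1$. $\square$

\begin{thm}\label{extremal}
Let $V\subset\PP^{N}$ be a projective manifold of dimension $n$ and let
$d\geq4$ be even. Suppose that $V$ satisfies $(P_{d})$, and that two general
points lie on a smooth conic $C\subset V$ with $-K_{V}\cdot C=n+d$. Then
$Pic(V)$ is generated by $\mathcal{O}_{V}(1)$, and one of the following holds:
\begin{enumerate}
\item $V\cong Q^{d}$;
\item $d=4$ and $V\cong\GG_{2}(k)$, with $k\geq5$;
\item $d=6$ and $V\cong\mathbb{S}$;
\item $d=8$ and $V\cong E_{6}/P_{1}$.
\end{enumerate}
\end{thm}

{\em Proof.} We have $\delta\geq d$ by Theorem \ref{lqel}(1), and
$\delta\leq d$ by Lemma \ref{secant}. Hence $V$ is LQEL of type $d$. By Theorem
\ref{lqel}, $V$ is Fano and $\mathcal{O}_{V}(1)$ generates $Pic(V)$. By the
same theorem, $Z_{x}\subset\PP^{n-1}$ is a linearly normal QEL manifold of type
$d-2$, with $SZ_{x}=\PP^{n-1}$. It satisfies $(P_{d-2})$ by Lemma
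\ref{descend}. We argue by induction on $d$.

If $d=4$, then $Z_{x}$ is $\PP^{1}\times\PP^{n/2-1}$ by Lemma \ref{segre}.
Theorem \ref{mok} gives $V\cong\GG_{2}(n/2+2)$, which is $Q^{4}$ when $n=4$.

Let $d\geq6$. By Theorem \ref{lqel}(1), the manifold $Z_{x}$ satisfies our
hypotheses with $d-2$ in place of $d$. So it is one of the listed varieties.
Being linearly normal, it is in its minimal embedding. The secant variety is
not the ambient space for $\GG_{2}(k)$ with $k\geq6$, nor for $E_{6}/P_{1}$.
Thus $Z_{x}$ is $Q^{d-2}$, or $\GG_{2}(5)$ with $d=6$, or $\mathbb{S}$ with
$d=8$. We conclude by Theorem \ref{mok}. $\square$

\subsection{The last two families}

It remains to produce the conics. The next proof uses the fact that $d$ is a
multiple of four.

\begin{lem}\label{conics}
Let $(X,D)$ be as in the second case of Theorem \ref{ample}, and suppose that
$D$ is a hyperplane section of $X\subset\PP^{N}$. Then $X$ is conic-connected.
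\end{lem}

{\em Proof.} By Mori's theorem, $X$ is covered by rational curves of
anticanonical degree at most $n+1$. The index $\iota=(n+d)/2$ is greater than
$(n+1)/2$, so these curves are lines. The lines through a general point $x$ are
free. Hence they sweep out a cone $C_{x}$ of pure dimension $\iota-1$. The
class $\lambda$ of $C_{x}$ does not depend on the general point $x$, and it
belongs to $H^{n-d+2}(X,\RR)$.

Every nonzero primitive class of $X$ has type $(p,p)$ with $p$ even. By the
Lefschetz decomposition and the Hodge--Riemann relations, the form
\[
\alpha\longmapsto\int_{X}\alpha^{2}h^{d-2}
\]
is positive definite on $H^{n-d+2}(X,\RR)$. In particular $\lambda^{2}\neq0$.
So $C_{x}$ meets $C_{y}$ for general $x$ and $y$.

Since $X$ is not linear, $x$ and $y$ are joined by a chain of two distinct free
lines. This chain, marked at $x$ and $y$, is an unobstructed stable map, and it
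can be smoothed to a conic. Therefore some irreducible component of
$\overline{M}_{0,2}(X,2)$ has a smooth conic as its general member and
dominates $X\times X$. $\square$

\medskip

{\em Proof of Theorem \ref{main}.} The third condition implies the second one
by the table. The second one implies the first one by \S\ref{completion}.

Assume the first condition. We can suppose that we are in the second case of
Theorem \ref{ample}. The primitive cohomology of degree $d$ is a Hodge
structure of dimension one, so $X$ satisfies $(P_{d})$. By Lemma \ref{conics},
two general points lie on a smooth conic $C$, and
$-K_{X}\cdot C=2\iota=n+d$. Hence Theorem \ref{extremal} applies.

We have $n=md$ with $m\geq2$, so $X$ is not $Q^{d}$. If $d=4$, then
$X\cong\GG_{2}(2m+2)$. If $d=8$, then $X\cong E_{6}/P_{1}$. In both cases $D$
is a smooth divisor which generates $Pic(X)$, so the pair $(X,D)$ is standard.
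$\square$

\end{document}
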